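\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{atst}{Analyst's Traveling Salesman Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\thepart}{\Roman{part}}

\begin{document}

\title[Quasicircles and snowflakes]{Quasicircles and snowflakes in the Analyst's Traveling Salesman theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which sets can be visited by a simple curve with two-sided control on its distortion. A subset of the plane lies on a quasicircle through infinity if and only if two salesmen, each taking steps that are short compared with the distance between them, cannot trade places inside the set. Together with a bound on minimal spanning trees, this condition is necessary and sufficient for a planar set to lie on a bi-H\"older curve of dimension $s\in[1,2)$. Together with a Carleson condition on Jones' beta numbers, it characterizes the subsets of chord-arc curves in $\R^N$. We also characterize the metric spaces that admit a quasisymmetric, bi-H\"older, or bi-Lipschitz embedding into the line. As an application, we embed any finite metric space into the line, in polynomial time, with distortion polynomial in the optimal one.
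\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A traveling salesman problem asks for a good route through a given set of points. In analysis the set is usually infinite, the routes come from a fixed class of curves, and the task is to decide from the geometry of the set whether any route exists. For rectifiable curves in $\R^N$, the answer is due to Jones \cite{Jones} and Okikiolu \cite{Ok}. For H\"older curves, Badger, Naples, and Vellis \cite{BNV} found a sufficient condition, showed that it is not necessary, and constructed injective H\"older parameterizations of certain flat continua. In both problems, the salesman is allowed to come back near a place already visited. Chord-arc curves, snowflakes, and quasicircles forbid this. Each of these three classes of curves has a classical metric description. To our knowledge, no description of their \emph{subsets} was known.

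For $E\subset\R^N$ and a cube $Q$, let $\beta_E(Q)\diam Q$ be the infimum of the numbers $t\geq0$ such that $E\cap Q$ lies within distance $t$ of a line. Write $\Delta(\R^N)$ for the dyadic cubes and $3Q$ for the concentric triple of $Q$.

\begin{atst}[\cite{Jones,Ok}]
For every bounded set $E\subset\R^N$, the infimal length of a curve containing $E$ is comparable, with constants depending only on $N$, to
\[ \diam E+\sum_{Q\in\Delta(\R^N)}\beta_E(3Q)^2\diam Q. \]
\end{atst}

In this paper, we prove theorems with both a necessary half and a sufficient half for all three classes of simple curves. Flatness cannot decide the question: a line together with one point off the line lies on none of these curves (Example \ref{ex:line}). We show that this failure, and every other obstruction to lying on a quasicircle, is detected by sending out \emph{two} salesmen.

\subsection{Traveling Salesman theorems for simple curves}
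A \emph{$K$-quasiline} is the image of $\R$ under a $K$-quasiconformal homeomorphism of the plane, that is, a quasicircle through $\infty$. An \emph{$s$-snowflake} in $\R^N$ is the image of a map $f:\R\to\R^N$ with
\begin{equation}\label{e:biholder}
L^{-1}|t-t'|^{1/s}\leq |f(t)-f(t')|\leq L|t-t'|^{1/s}
\end{equation}
for all $t,t'$ and some $L\geq1$. A $1$-snowflake is called a \emph{chord-arc curve}.

\begin{definition}[swaps]
Let $(X,d)$ be a metric space and let $0<\e\leq1$. A \emph{position} is an ordered pair of distinct points of $X$. An \emph{$\e$-move} replaces a position $(x,y)$ by $(x',y)$, or a position $(y,x)$ by $(y,x')$, where
\[ d(x,x')<\e\max\{d(x,y),d(x',y)\}. \]
An \emph{$\e$-swap} is a finite sequence of $\e$-moves that leads from some position $(x,y)$ to $(y,x)$. We call $X$ \emph{$\e$-swap-free} if it has no $\e$-swap, and \emph{swap-free} if this holds for some $\e$.
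\end{definition}

Two salesmen can trade places on a circle or on a tripod. They cannot do so on a line or in the middle thirds Cantor set. The condition refers only to finite subsets of $X$, and on a finite set it is decided by a graph search.

\begin{thm}[Quasiconformal Traveling Salesman]\label{t:qc}
A set $E\subset\R^2$ lies on a quasiline if and only if it is swap-free. More precisely,
\begin{enumerate}
\item if $E$ lies on a $K$-quasiline, then $E$ is $\e(K)$-swap-free;
\item if $E$ is $\e$-swap-free, then $E$ lies on a $K(\e)$-quasiline.
\end{enumerate}
\end{thm}

Theorem \ref{t:qc} describes the subsets of arbitrary quasicircles on the sphere: move one point of the set to $\infty$ by a M\"obius transformation, and test whether the remaining points are swap-free.

To control the parameterization as well, we use spanning trees. For a finite set $F$ in a metric space and $s>0$, let
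\[ T_s(F):=\min\Big\{\sum_{\{x,y\}\in\mathcal T}d(x,y)^s:\ \mathcal T\text{ is the edge set of a tree with vertex set }F\Big\}. \]
We say that $X$ has \emph{$s$-balanced trees} if there is $M\geq 1$ such that
\begin{equation}\label{e:trees}
M^{-1}(\diam F)^s\leq T_s(F)\leq M(\diam F)^s\quad\text{for all finite }F\subset X.
\end{equation}

\begin{thm}[Bi-H\"older Traveling Salesman]\label{t:snow}
Let $1\leq s<2$. A set $E\subset\R^2$ lies on an $s$-snowflake in $\R^2$ if and only if it is swap-free and has $s$-balanced trees. For fixed $s$, the constant $L$ and the pair $(\e,M)$ depend only on each other.
\end{thm}

When $s=1$, the tree condition can be expressed with beta numbers, and the result holds in every dimension.

\begin{cor}[Chord-arc Traveling Salesman]\label{c:chord}
Let $N\geq2$. A set $E\subset\R^N$ lies on a chord-arc curve in $\R^N$ if and only if it is swap-free and
\begin{equation}\label{e:carleson}
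\sup_{x\in\R^N,\,r>0}\ \frac1r\sum_{\substack{Q\in\Delta(\R^N)\\ Q\subset B(x,r)}}\beta_E(3Q)^2\diam Q<\infty.
\end{equation}
\end{cor}

\subsection{Parameterizations of metric spaces}
The same conditions apply without an ambient space. Recall that an injective map $g:X\to\R$ is \emph{quasisymmetric} if there is a homeomorphism $\omega$ of $[0,\infty)$ such that $|g(x)-g(y)|\leq\omega(t)|g(x)-g(z)|$ whenever $d(x,y)\leq t\,d(x,z)$.

\begin{thm}\label{t:metric}
Let $(X,d)$ be a metric space and let $s>0$.
\begin{enumerate}
\item $X$ admits a quasisymmetric embedding into $\R$ if and only if it is swap-free and doubling.
\item There is a map $g:X\to\R$ with $|g(x)-g(y)|$ uniformly comparable to $d(x,y)^s$ if and only if $X$ is swap-free and has $s$-balanced trees. In particular, $X$ admits a bi-Lipschitz embedding into $\R$ if and only if it is swap-free and has $1$-balanced trees.
\item Suppose that $X$ is swap-free. Then $X$ is a $(1/s)$-H\"older image of a subset of $[0,1]$ if and only if $\sup_FT_s(F)<\infty$. In that case the map can be chosen injective.
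\end{enumerate}
\end{thm}

Combining (1) with Theorem \ref{t:qc}, we see that any planar set that embeds quasisymmetrically into a line is carried into a line by a quasiconformal homeomorphism of the whole plane. Part (3) may be compared with \cite[Proposition 1.3]{BNV}, which gives an injective H\"older parameterization of a flat continuum under a lower density hypothesis. The proof of (2) is effective.

\begin{cor}\label{c:algorithm}
There is a polynomial time algorithm that embeds any finite metric space $X$ into $\R$ with distortion at most $16c^7$, where $c$ is the least distortion of any embedding of $X$ into $\R$.
\end{cor}

We leave two questions aside. We do not characterize subsets of general H\"older curves. Also, when $N\geq3$, we extend the parameterizations of Theorem \ref{t:metric} to curves inside $\R^N$ only in the chord-arc case.

\subsection{Overview of the proof of Theorem \ref{t:qc}}
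The proof has a combinatorial half and a planar half. In the first, we decide the order of the visits. If there is no swap, then we can label one point of each pair as the earlier one, so that moves preserve the labels. This relation need not be transitive. Nevertheless, sorting with it as though it were transitive produces a linear order in which every interval has diameter comparable to the distance between its endpoints.

The polygon that visits the points in this order may cross itself at every scale. Removing the crossings one scale after another is dangerous, because each repair could worsen the constant available for the next. Instead, we enclose the set in disjoint Jordan domains at each of a sparse sequence of scales. The geometry of these domains depends only on the constant of the order. We then link consecutive generations by polygonal arcs. Long domains are visited in the original order, and short domains are picked up by bounded detours. The errors are additive and form a geometric series. For Theorem \ref{t:snow}, we replace each edge of the resulting curve by a von Koch arc.

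\subsection{Related Work}
The closest earlier results are due to MacManus, who gave sufficient conditions for a planar set, such as a uniformly disconnected set, to lie on a quasicircle \cite{Mac99}. He also extended bi-Lipschitz maps from subsets of the line into the plane \cite{Mac95}. Badger and Vellis \cite{BV} placed sets of Assouad dimension less than one on bi-Lipschitz curves; see \cite{IV} for a recent use. Balka and Keleti \cite{BK} characterized the compact H\"older images of subsets of an interval by a minimum over all orderings of finite subsets. The topological ancestor of Theorem \ref{t:qc} is the Moore--Kline description of the closed subsets of planar arcs \cite{MK}.

The swap condition is a quantitative form of Eilenberg's criterion \cite{Eil}: a nondegenerate connected space can be ordered when its space of pairs of distinct points is disconnected. Its relatives in graph theory are Gallai's implication classes \cite{Gal} and the invertible pairs of \cite{FHHR}. Sorting a nontransitive relation by pivots is an idea from \cite{ACN}. The orders that we produce are those of Zindulka's monotone spaces; see \cite{NZ}. Orders with constant $1$ correspond to Robinson matrices, which are characterized by forbidden configurations in \cite{LST}. The algorithm of Chepoi and Seston \cite{CS} for fitting Robinson matrices, applied to $\log d$, already finds an order whose constant is polynomial in the best one. The shadows of \S\ref{s:prelim} are a variant of the ``following'' arcs in \cite{Mackay}.

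A bound of the form $c^{O(1)}$ for embeddings into the line was obtained for weighted trees in \cite{BCIS}. For general metrics, the distortion in \cite{BCIS} and the running time in \cite{NR} depend on the ratio of the largest distance to the smallest one.

\part{Proof of the Traveling Salesman Theorems}

In \S\ref{s:prelim}, we collect basic facts about monotone orders, and in \S\ref{s:sort}, we construct such orders on swap-free spaces. The domains that enclose a planar set at a single scale are built in \S\ref{s:pieces}. In \S\ref{s:algorithm}, we thread a curve through them and prove Theorem \ref{t:qc}. Theorem \ref{t:snow} is proved in \S\ref{s:holder}.

\section{Preliminaries}\label{s:prelim}

\subsection{Monotone orders}
In a linearly ordered set, we write $[x,z]=\{y:x\leq y\leq z\}$. A linear order on a metric space is \emph{$C$-monotone}, where $C\geq1$, if
\begin{equation}\label{e:mono}
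\diam[x,z]\leq C\,d(x,z)\quad\text{whenever }x\leq z.
\end{equation}
This property passes to subsets. In a finite ordered space, a \emph{gap} is a pair of consecutive points, and its \emph{length} is their distance.

\begin{lem}\label{l:gaps}
Let $F$ be a finite space with a $C$-monotone order, and let $g_1,\dots,g_m$ be the lengths of its gaps. Then $T_s(F)\leq\sum_i g_i^s\leq C^sT_s(F)$ for all $s>0$.
\end{lem}

\begin{proof}
The gaps form a spanning tree, which gives the first inequality. For $t>0$, let $n(t)$ be the number of gaps longer than $Ct$. These gaps cut $F$ into $n(t)+1$ intervals. By \eqref{e:mono}, points in different intervals are more than $t$ apart. Hence every spanning tree has at least $n(t)$ edges longer than $t$. Integrating against $st^{s-1}\,dt$ gives $\sum_i(g_i/C)^s\leq T_s(F)$.
\end{proof}

\subsection{Shadows}
Let $E\subset\R^2$ carry a $C$-monotone order and let $J\subset E$ be an interval. A \emph{shadow in $J$ with error $r$} of a path $\gamma:[0,1]\to\R^2$ is a nondecreasing map $\pi:[0,1]\to J$ such that $|\gamma(t)-\pi(t)|\leq r$ for all $t$. Erasing loops from a path does not increase the error.

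\begin{lem}\label{l:shadow}
Suppose that $\gamma$ has a shadow in $[x,z]$ with error $r$.
\begin{enumerate}
\item $\diam\gamma([t,t'])\leq C|\gamma(t)-\gamma(t')|+(2C+2)r$ for all $t\leq t'$.
\item If $|\gamma(0)-x|\leq r$ and $|\gamma(1)-z|\leq r$, then every $y\in[x,z]$ is within distance $(2C+1)r$ of $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply \eqref{e:mono} to $[\pi(t),\pi(t')]$. For (2), we may assume that $\pi(0)=x$ and $\pi(1)=z$. There are arbitrarily close times $t\leq t'$ with $\pi(t)\leq y\leq\pi(t')$. For such times, $|y-\gamma(t)|\leq C(2r+|\gamma(t)-\gamma(t')|)+r$.
\end{proof}

\section{Ordering swap-free spaces}\label{s:sort}

\begin{thm}\label{t:order}
A metric space with a $C$-monotone order is $(1/C)$-swap-free. Conversely, an $\e$-swap-free metric space has a $4\e^{-3}$-monotone order.
\end{thm}

\begin{proof}
If $y$ lies between $x$ and $x'$ in a $C$-monotone order, then $d(x,y)$ and $d(x',y)$ are at most $C\,d(x,x')$. Thus, no $(1/C)$-move changes which salesman comes first in the order, and there is no swap.

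For the converse, we may assume that $X$ is finite. Indeed, the linear orders on $X$ form a compact subset of $\{0,1\}^{X\times X}$, and \eqref{e:mono} is a family of closed conditions, each involving at most four points. Put $A=1/\e$.

Moves are reversible, so they divide the positions into equivalence classes. The involution $(x,y)\mapsto(y,x)$ permutes the classes, and by hypothesis it fixes none. Choose one class from each orbit, and write $x\to y$ if $(x,y)$ belongs to a chosen class. For distinct $x$ and $y$, exactly one of $x\to y$ and $y\to x$ holds. Moreover,
\begin{equation}\label{e:twopath}
a\to b\to c\quad\Longrightarrow\quad\max\{d(a,b),d(b,c)\}\leq A\,d(a,c).
\end{equation}
Otherwise, a move would lead from $(a,b)$ to $(c,b)$, and we would have $c\to b$.

To order a set $S\subset X$, pick any \emph{pivot} $p\in S$. List $S^-=\{x\in S:x\to p\}$ first, then $p$, and then $S^+=\{x\in S:p\to x\}$. Order $S^-$ and $S^+$ recursively. We start with $S=X$, and call the sets that arise \emph{cells}.

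Let $x<y<z$. We claim that
\begin{equation}\label{e:sortclaim}
\max\{d(x,y),d(y,z)\}\leq 2A^3d(x,z).
\end{equation}
Let $S$ be the smallest cell containing $x$ and $z$, and let $p$ be its pivot, so that $x\leq p\leq z$. If $p=y$, then $x\to y\to z$, and \eqref{e:twopath} applies. By symmetry, we may therefore assume that $y<p$. Either $p=z$ or $x\to p\to z$, so
\[ \max\{d(x,p),d(p,z)\}\leq A\,d(x,z). \]
Let $q$ be the pivot of the smallest cell containing $x$ and $y$. Then $x,y,q\in S^-$. If $q\in\{x,y\}$, then $x\to y\to p$, and $d(y,p)\leq A\,d(x,p)$. Otherwise, $x\to q\to p$ and $q\to y\to p$, so
\[ d(y,p)\leq A\,d(q,p)\leq A^2d(x,p). \]
In both cases $d(y,p)\leq A^3d(x,z)$, and \eqref{e:sortclaim} follows from the triangle inequality. Consequently, $\diam[x,z]\leq4A^3d(x,z)$.
\end{proof}

\section{Pieces at a single scale}\label{s:pieces}

In \S\S\ref{s:pieces}--\ref{s:holder}, $E\subset\R^2$ is a finite set with at least two points and a $C$-monotone order. Intervals are taken in $E$. Unless we say otherwise, $a\lesssim b$ means that $a/b$ is bounded in terms of $C$ alone, and $a\simeq b$ means $a\lesssim b\lesssim a$. The \emph{polygon} of an interval is the piecewise linear path that visits its points in order.

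Fix $\delta>0$. A \emph{$\delta$-run} is a maximal interval whose gaps all have length at most $\delta$. By \eqref{e:mono}, points in different $\delta$-runs are more than $\delta/C$ apart. The \emph{$\delta$-grid} is the grid of closed axis-parallel squares of side $\delta/(50C)$ with a vertex at the origin.

\begin{lem}\label{l:pieces}
There is a finite family of pairwise disjoint closed Jordan domains, called \emph{pieces}, each of which is a union of squares of the $\delta$-grid. Each piece $P$ contains a nonempty interval $J_P$, called its \emph{spine}, and the following hold.
\begin{enumerate}
\item[(P1)] Every disc $B(x,\delta/(3C))$ with $x\in E$ lies in a piece.
\item[(P2)] The gaps of $J_P$ have length at most $\delta$, and its polygon lies in $P$. Every point of $P$ is joined to a point of $J_P$ by a path in $P$ of diameter $\lesssim\delta$.
\item[(P3)] Each endpoint of $J_P$ is at distance $\lesssim\delta$ from an endpoint of a $\delta$-run.
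\end{enumerate}
\end{lem}

\begin{proof}
Put $h=\delta/(50C)$. If $x$ belongs to the run $I$, let
\[ \rho(x)=\min\{\delta,\tfrac13\dist(x,E\setminus I)\}\geq\delta/(3C). \]
Take the squares of the grid of mesh $3h$ that meet $B(x,\rho(x))$, enlarge each to the concentric square of side $5h$, and let $U_x$ be their union. Then $U_x$ is connected, and
\[ B(x,\rho(x))\subset U_x\subset B(x,\rho(x)+8h). \]
If $x$ and $y$ lie in different runs, then $\rho(x)+\rho(y)+16h<|x-y|$, so $U_x$ and $U_y$ are disjoint.

The left sides of the enlarged squares have abscissa $2h$ modulo $3h$, and the right sides have abscissa $h$ modulo $3h$. Thus, $U=\bigcup_xU_x$ is nowhere pinched at a corner, and its components are polygonal discs with holes. Fill in the holes. Any two of the resulting Jordan domains are nested or disjoint. The pieces are the maximal ones. Property (P1) is clear.

Let the piece $P$ come from the component $U_0$ of $U$. Then $U_0$ is a union of sets $U_x$ with $x$ in a single run $I=[\alpha,\beta]$. Let $\alpha^*$ be the last point of $I$ in $B(\alpha,3C\delta)$, let $\beta^*$ be the first point of $I$ in $B(\beta,3C\delta)$, and put
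\[ J=\{x\in I:\alpha^*<x<\beta^*\}. \]
If $x\in J$ and $y\in E\setminus I$, then $\alpha$ or $\beta$ lies between $x$ and $y$, so $|x-y|>3\delta$. Hence $\rho=\delta$ on $J$. It follows that $V=\bigcup_{x\in J}U_x$ is connected and contains the polygon of $J$. On the other hand, $[\alpha,\alpha^*]$ and $[\beta^*,\beta]$ have diameter at most $3C^2\delta$. Thus, $U_0\setminus V$ lies in two discs of radius $\lesssim\delta$ centered at $\alpha$ and $\beta$.

\emph{Case 1: $U_0$ does not meet $V$.} Then $\diam P=\diam U_0\lesssim\delta$. Take any point of $I\cap U_0$ as the spine. Properties (P2) and (P3) follow.

\emph{Case 2: $U_0$ meets $V$.} Put $J_P=J$. Only the last assertion of (P2) needs proof. From a point of $U_0$, follow a path in $U_0$ until it first reaches $V$, say in $U_x$, and then go to $x$ inside $U_x$. Before reaching $V$, the path stays in the two discs above, so its diameter is $\lesssim\delta$.

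Now let $w\in P\setminus U_0$. The loop $\partial P\subset U_0$ winds around $w$. Cut it into arcs of diameter at most $\delta$, and assign to each cut point a point of $J$ at distance $\lesssim\delta$. By \eqref{e:mono}, consecutive assigned points bound a part of the polygon of $J$ of diameter $\lesssim\delta$. Therefore, $\partial P$ is homotopic, within distance $\lesssim\delta$ of $J$, to a loop that runs back and forth along this polygon. Such a loop is contractible in the polygon, so $\dist(w,J)\lesssim\delta$. Move from $w$ straight towards a nearest point of $J$ until you reach $U_0$, and then continue as before.
\end{proof}

The next lemma records the properties of pieces that we use to route the curve.

\begin{lem}\label{l:geometry}
Let $P$ be a piece with spine $J=[a,b]$, and let $r\geq\delta$.
\begin{enumerate}
\item Let $u\in P$ and $y\in E$ with $|u-y|\leq r$. If $y\geq b$, then $|u-b|\lesssim r$. If $y\leq a$, then $|u-a|\lesssim r$.
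\item Let $u,v\in P$ and let $x\leq z$ in $E$, with $|u-x|\leq r$ and $|v-z|\leq r$. Then there is a path in $P$ from $u$ to $v$ that has a shadow in $[x,z]$ with error $\lesssim r$. The path can be taken in the interior of $P$, except for its endpoints.
\item Let $e\in\{a,b\}$ and $u,v\in\partial P\cap B(e,r)$. Then one of the arcs of $\partial P$ from $u$ to $v$ stays within distance $\lesssim r$ of $e$.
\item $\dist(a,\partial P)\lesssim\delta$ and $\dist(b,\partial P)\lesssim\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $x\in J$ with $|u-x|\lesssim\delta$. The endpoint in question lies between $x$ and $y$, so \eqref{e:mono} applies.

(2) Use (P2) to join $u$ to $x'\in J$ and $v$ to $z'\in J$, and follow the polygon of $J$ from $x'$ to $z'$. Note that $|x-x'|\lesssim r$ and $|z-z'|\lesssim r$.

If $x'\leq z'$, then the path has a shadow in $[x',z']$ with error $\lesssim\delta$. Replace values below $x$ by $x$, and values above $z$ by $z$. By \eqref{e:mono}, this moves each value by $\lesssim r$.

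If $z'<x'$, then either $x'\in[z',z]$ or $z\in[x,x']$. In both cases $|x'-z'|\lesssim r$, so the constant shadow $x$ works. Finally, a small perturbation pushes the path into the interior of the polygonal domain $P$.

(3) Say $e=b$; the other case is symmetric. By (2), some path in $P$ joins $u$ to $v$ within distance $\lesssim r$ of $b$. Suppose that the two arcs contain points $u'$ and $v'$, respectively, at distance more than $R$ from $b$. Choose $x,z\in J$ at distance $\lesssim\delta$ from $u',v'$, and say $x\leq z$. Every $y\in[x,z]$ satisfies $|y-b|\geq|z-b|/C$, because $z\in[y,b]$. By (2), some path in $P$ joins $u'$ to $v'$ at distance at least $R/C-O(\delta)$ from $b$. The endpoints of the two paths alternate on the Jordan curve $\partial P$, so the paths meet. Hence $R\lesssim r$.

(4) It suffices to show that every circle contained in $P$ has radius $R\lesssim\delta$. Place points $u_i$ in cyclic order on the circle, with spacing at most $\delta$, and choose $x_i\in J$ with $|u_i-x_i|\lesssim\delta$. If all the $x_i$ coincide, then we are done. Otherwise, two points $u_i$ for which $x_i$ is least and greatest cut the circle into two arcs. Let $u_j$ be within $\delta$ of the midpoint of the longer arc. Then $x_j$ lies between $x_i$ and $x_{i+1}$ for two consecutive points $u_i,u_{i+1}$ of the shorter arc. By \eqref{e:mono}, $|u_j-u_i|\lesssim\delta$. Since the midpoint of the longer arc is at distance at least $R$ from the shorter arc, $R\lesssim\delta$.
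\end{proof}

Using (4), we choose two distinct points of $\partial P$, each the midpoint of a side of a grid square: an \emph{entry port} at distance $\lesssim\delta$ from $a$, and an \emph{exit port} at distance $\lesssim\delta$ from $b$.

\section{Traveling Salesman algorithm}\label{s:algorithm}

For points $w,w'$ on a simple curve $\G$, let $\G[w,w']$ be the subarc between them.

\begin{prop}\label{p:curve}
For every $\zeta>0$, there is a simple polygonal curve $\G$ that begins and ends with a ray, passes within distance $\zeta$ of every point of $E$, and satisfies
\begin{equation}\label{e:bt}
\diam\G[w,w']\lesssim|w-w'|\quad\text{for all }w,w'\in\G.
\end{equation}
\end{prop}

\subsection{Levels}
Put $\delta_k=\lambda^{-k}\diam E$, where $\lambda\geq3$ is an odd integer. For $k\geq1$, the \emph{pieces of level $k$} are given by Lemma \ref{l:pieces} with $\delta=\delta_k$. The only piece of level $0$ is a square $D_0$ of side $\simeq\delta_0$, made of squares of the $\delta_0$-grid, that contains the discs $B(x,\delta_0)$, $x\in E$. Its spine is any one point of $E$, and we place its ports on its left and right sides. Then (P1)--(P3) and Lemma \ref{l:geometry} hold for $D_0$ as well.

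By (P2), a piece of level $k+1$ is a connected set within distance $\lesssim\delta_{k+1}$ of $E$. By (P1), we can fix $\lambda$, depending only on $C$, so large that each such piece lies in the interior of a piece of level $k$. We call it a \emph{child} of that piece. Because $\lambda$ is odd, a port of level $k$ is also the midpoint of a side of the $\delta_{k+1}$-grid. Fix $n\geq1$ so large that all $\delta_n$-runs are single points and all pieces of level $n$ have diameter less than $\zeta$. We stop at level $n$, so these pieces have no children.

Until the end of \S\ref{s:short}, fix a piece $D$ of level $k\leq n$. Write $\delta=\delta_k$, and let $h\simeq\delta$ be the mesh of the $\delta_{k+1}$-grid. Let $W$ be the interior of $D$ with the children removed. Let $\mathcal G$ be the graph whose vertices are the centers of the squares of this grid in $\overline W$, with a straight edge between squares that share a side. Each port of $D$ or of a child is joined to the center of the adjacent square in $\overline W$ by a \emph{half-edge}.

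We will use two operations on a path whose endpoints are ports or vertices of $\mathcal G$, and which otherwise lies in the interior of $D$.

\emph{Detouring.} Follow the path. When it meets a child $P$, replace the part from that time to its last visit to $P$ by an arc of $\partial P$, and continue. At the end, push these arcs slightly into $W$, keeping the endpoints of the path fixed. We specify below which arcs to use.

\emph{Rounding.} Given a path that lies in $W$ except for its endpoints, perturb it to avoid the corners of the grid. Replace it by the walk in $\mathcal G$ through the squares that it visits. Erase loops, and add the half-edges to any ports at its ends. This increases the error of a shadow by $\lesssim h$.

\subsection{Long children}\label{s:long}
Let $\Lambda\geq1$ be a constant to be chosen in this subsection; until then, implicit constants do not depend on $\Lambda$. Call a child \emph{long} if its spine has diameter at least $\Lambda\delta$, and \emph{short} otherwise. Spines of distinct children are disjoint intervals. We can therefore list the long children $P_1,\dots,P_m$, where $m\geq0$, so that their spines $[a_i,b_i]$ are in increasing order. Put
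\[ b_0=\min(E\cap D),\qquad a_{m+1}=\max(E\cap D),\qquad G_i=[b_i,a_{i+1}]\quad(0\leq i\leq m). \]
The spine of a short child lies in one of the intervals $G_i$. By \eqref{e:mono},
\begin{equation}\label{e:separated}
\dist(G_i,G_j)\geq\Lambda\delta/C\quad\text{for }i\neq j,
\end{equation}
since a long spine lies between $G_i$ and $G_j$. By Lemma \ref{l:geometry}(1), the points $b_0$ and $a_{m+1}$ are at distance $\lesssim\delta$ from the first and last points of $J_D$, respectively.

Fix $0\leq i\leq m$. By Lemma \ref{l:geometry}(2), there is a path in $D$ from the exit port of $P_i$ to the entry port of $P_{i+1}$ that has a shadow in $G_i$ with error $\lesssim\delta$. When $i=0$, the path starts at the entry port of $D$ instead, and when $i=m$, it ends at the exit port of $D$. We detour this path. Suppose that a child $P$ is met at $u$ and left for the last time at $v$.

\emph{Case 1: $J_P\not\subset G_i$.} Then either $\max J_P\leq\min G_i$ or $\min J_P\geq\max G_i$. By Lemma \ref{l:geometry}(1), both $u$ and $v$ are at distance $\lesssim\delta$ from the same endpoint of $J_P$. By Lemma \ref{l:geometry}(3), we can use an arc of $\partial P$ of diameter $\lesssim\delta$.

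\emph{Case 2: $J_P\subset G_i$.} Then $P$ is short, and we use either arc. It has diameter $\lesssim\Lambda\delta$ and stays within distance $\lesssim\delta$ of $G_i$.

Keep the shadow constant along each detour, and round the resulting path. We obtain a simple path $\gamma_i$ that has a shadow in $G_i$ with error $\lesssim\Lambda\delta$. It lies within distance $L_0\delta$ of $G_i$, where $L_0\geq1$ depends on $C$ but not on $\Lambda$. Set $\Lambda=3CL_0$. By \eqref{e:separated}, the paths $\gamma_0,\dots,\gamma_m$ are pairwise disjoint. From now on, $\Lambda$ is absorbed into the implicit constants. In particular, short children have diameter $\lesssim\delta$.

\subsection{Short children}\label{s:short}
For a short child $P$, let $v_P$ be the vertex of $\mathcal G$ next to its entry port. We claim that the distance in $\mathcal G$ from $v_P$ to the vertices of the paths $\gamma_i$ is $\lesssim1$.

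Choose $y\in J_P$, and let $G_i$ contain $y$. By Lemma \ref{l:shadow}(2), some vertex of $\gamma_i$ is at distance $\lesssim\delta$ from $y$. By Lemma \ref{l:geometry}(2), this vertex is joined to $v_P$ by a path in $D$ that stays within distance $\lesssim\delta$ of $y$. We detour this path. A detour around $P$ has diameter $\lesssim\delta$. The spine of any other child lies on one side of $y$, so Lemma \ref{l:geometry}(1) and (3) give a detour of diameter $\lesssim\delta$ around that child too. Rounding gives a simple path in $\mathcal G$ of diameter $\lesssim h$, which proves the claim.

Call the vertices of the paths $\gamma_i$ \emph{roots}. For every other vertex of $\mathcal G$ that is connected to a root, choose a neighbor that is closer to the set of roots. Following these choices from $v_P$ leads to a root in $\lesssim1$ steps. For each root $v$ reached in this way, let $Y_v$ be the union of the paths that end at $v$, the short children from which they came, and the half-edges to the entry ports of those children. Then $Y_v$ is connected and $\diam Y_v\lesssim\delta$.

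The sets $Y_v$ are at distance at least $h/2$ from one another, from $\partial D$, and from the long children. Hence their open $(h/5)$-neighborhoods $N_v$ are pairwise disjoint subsets of $D$ that miss the long children. Each $N_v$ meets $\bigcup_i\gamma_i$ in a single short subarc through $v$.

Replace this subarc by a route in $N_v$ with the same endpoints that passes once through each child in $Y_v$, from its entry port to its exit port. Outside the children, the route is to consist of disjoint simple polygonal arcs with axis-parallel segments, which meet the boundaries of the children only at the ports, and perpendicularly. Such a route can be drawn one arc at a time. Indeed, at every stage the part already used is an arc with discs strung along it, attached to $\partial N_v$ at one point. Removing it, together with the remaining disjoint discs, leaves the connected open set $N_v$ connected.

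Up to translation and scaling, only $\lesssim1$ configurations can occur, where a configuration consists of $Y_v$, the ports of its children, and the subarc through $v$. We fix one route for each configuration and always use that route.

Let $\Sigma_D$ be the union of all the arcs that are now drawn outside the children. These arcs link the entry port of $D$ to the exit port of $D$ through all the children. In a disc of radius $\delta$, the set $\Sigma_D$ together with the boundaries of $D$ and its children forms one of $\lesssim1$ patterns, up to translation and scaling. Consequently, there is $\eta_0>0$, depending only on $C$, with the following properties.
\begin{enumerate}
\item[(A1)] The maximal segments of $\Sigma_D$ have length at least $\eta_0\delta$. Two of them that do not share an endpoint are at least $\eta_0\delta$ apart.
\item[(A2)] The distance from $w\in\Sigma_D$ to $\partial W$ is at least $\eta_0\min\{\delta,t\}$, where $t$ is the distance from $w$ to the nearest port of $D$ or of a child.
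\end{enumerate}

\subsection{Assembling the curve}
Starting at level $n$ and working upwards, define
\[ \G_D=\Sigma_D\cup\bigcup_{P\text{ a child of }D}\G_P. \]
This is a simple arc in $D$ from its entry port to its exit port. Let $\G$ be the union of $\G_{D_0}$ and the two horizontal rays that leave $D_0$ from its ports. Then $\G\cap D=\G_D$ for every piece $D$. The curve visits every piece of level $n$, so it passes within distance $\zeta$ of every point of $E$.

\begin{lem}\label{l:global}
If $D$ has level $k$, then $\G_D$ has a shadow in $J_D$ with error $\lesssim\delta_k$.
\end{lem}

\begin{proof}
Suppose that the lemma holds at level $k+1$ with error $A\delta_{k+1}$; at level $n$ there is nothing to assume. On each long child, use its shadow in $[a_i,b_i]$. On $\gamma_i$, use the shadow in $G_i$, and keep it constant along each route inserted in \S\ref{s:short}, including the arcs inside the short children. On these parts the error is $\lesssim\delta_k$. Together, the shadows form a nondecreasing map into $[b_0,a_{m+1}]$.

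Replace values outside $J_D$ by the nearer endpoint of $J_D$ in the order. By \eqref{e:mono}, this moves each value by $\lesssim\delta_k$. The total error is at most $A\delta_{k+1}+A_0\delta_k$, where $A_0$ depends only on $C$. The choice $A=2A_0$ closes the induction.
\end{proof}

\begin{lem}\label{l:local}
There is $\eta>0$, depending only on $C$, with the following property. If $D$ has level $k$ and $w\in\Sigma_D$, then $\G\cap B(w,\eta\delta_k)$ lies in a subarc of $\G$ that is straight or has a single corner, which is a right angle.
\end{lem}

\begin{proof}
The segments on both sides of a port are perpendicular to the boundary. Distinct pieces of one level are separated by at least one mesh of their grid, and a child is at least one mesh of its grid away from the boundary of its parent. By (A1) and $\lambda\lesssim1$, there is therefore $\eta_1\simeq1$ such that $\G$ is a straight segment in the disc of radius $2\eta_1\delta_k$ about any port of $D$ or of a child. This settles the case in which $w$ is within $\eta_1\delta_k$ of such a port. Otherwise, if $\eta$ is small, then $B(w,\eta\delta_k)\subset W$ by (A2), and (A1) applies.
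\end{proof}

\begin{proof}[Proof of Proposition \ref{p:curve}]
It remains to check \eqref{e:bt}. We may assume that $\eta\leq1/(50C\lambda)$. Suppose first that $w,w'\in D_0$, and let $D$ be the piece of greatest level $k$ that contains both points. If $|w-w'|\geq\eta\delta_k$, then \eqref{e:bt} follows from Lemma \ref{l:global} and Lemma \ref{l:shadow}(1). If $|w-w'|<\eta\delta_k$, then the points cannot lie in two different children, and they do not lie in the same child. Thus, one of them is in $\Sigma_D$, and Lemma \ref{l:local} gives \eqref{e:bt}.

Now suppose that $w$ is on a ray and $w'$ is not on the same ray. Then $\diam\G[w,w']\lesssim\delta_0+|w-w'|$. This suffices unless $|w-w'|<\eta\delta_0/2$. In that case, both points lie on the straight segment through a port of $D_0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:qc}}
By Ahlfors' theorem \cite{Ahl}, a Jordan curve $\G$ through $\infty$ is a $K$-quasiline if and only if $\diam\G[w,w']\leq C'|w-w'|$ for all finite points $w,w'\in\G$, where $K$ and $C'$ depend only on each other. Thus, the order along a quasiline is monotone, and (1) follows from Theorem \ref{t:order}.

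For (2), let $E\subset\R^2$ be any $\e$-swap-free set, which we may assume contains two distinct points $a$ and $b$. Choose finite sets $\{a,b\}\subset E_1\subset E_2\subset\cdots$ whose union is dense in $E$. By Theorem \ref{t:order} and Proposition \ref{p:curve}, there are $K(\e)$-quasiconformal homeomorphisms $f_j$ of the plane such that $f_j(\R)$ passes within $1/j$ of every point of $E_j$. After precomposing with real affine maps, we may assume that $f_j(0)\to a$ and $f_j(1)\to b$. By compactness of normalized quasiconformal maps \cite[\S II.5]{LV}, a subsequence converges locally uniformly, together with its inverses, to a $K(\e)$-quasiconformal homeomorphism $f$. The closed set $f(\R)$ contains every $E_j$, and hence $E$. \qed

\section{Bi-H\"older parameterization}\label{s:holder}

We first prove the necessary half of Theorem \ref{t:snow}. Suppose that $g:X\to\R$ has $|g(x)-g(y)|$ comparable to $d(x,y)^s$; for a subset of a snowflake, take $g=f^{-1}$. The order induced by $g$ is monotone, so $X$ is swap-free by Theorem \ref{t:order}. Also, $T_s(F)$ is comparable to $T_1(g(F))=\diam g(F)$, which is comparable to $(\diam F)^s$. Thus, \eqref{e:trees} holds.

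For the sufficient half, let $1\leq s<2$, and assume that the finite ordered set $E$ satisfies \eqref{e:trees}. In this section, implicit constants may also depend on $s$ and $M$. Let $\G$ be the curve of \S\ref{s:algorithm}.

\subsection{Edges}
Fix a small constant $\tau>0$. For each piece $D$ of level $k$, cut the segments of $\Sigma_D$ into \emph{edges of level $k$}, with lengths between $\tau\delta_k$ and $2\tau\delta_k$. Cut the rays into edges $e$ whose lengths $|e|$ are between $\tau$ and $2\tau$ times $\delta_0+\dist(e,D_0)$. By Lemma \ref{l:local} and its proof, we can choose $\tau\simeq1$ so that the following holds.
\begin{enumerate}
\item[(E)] The edges within distance $10|e|$ of an edge $e$ have length $\simeq|e|$. They lie in a subarc of $\G$ that is straight or has one right angle.
\end{enumerate}
Note also that $\dist(e,E)\lesssim|e|$ for every edge $e$.

\begin{lem}\label{l:mass}
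Let $e_0,\dots,e_l$ be consecutive edges, and suppose that $r=\dist(e_0,e_l)$ is greater than $5\max\{|e_0|,|e_l|\}$. Then $\sum_i|e_i|^s\simeq r^s$.
\end{lem}

\begin{proof}
Choose $x_i\in E$ with $\dist(x_i,e_i)\lesssim|e_i|$. By (E), $|x_i-x_{i+1}|\lesssim|e_i|$. The steps of this chain connect the set $\{x_0,\dots,x_l\}$, so the lower bound in \eqref{e:trees} gives $|x_0-x_l|^s\lesssim\sum_i|e_i|^s$. Since $r\lesssim|x_0-x_l|+|e_0|+|e_l|$, we get $r^s\lesssim\sum_i|e_i|^s$.

For the upper bound, \eqref{e:bt} shows that the edges $e_i$ lie in a disc of radius $\lesssim r$. The edges on the rays have geometrically increasing lengths, so they contribute $\lesssim r^s$.

We claim that an edge of level $k$ is at distance $\lesssim\delta_k$ from an endpoint of a $\delta_{k+1}$-run. This is clear for $k=n$, so let $k<n$ and let the edge lie in $\Sigma_D$. It is at distance $\lesssim\delta_k$ from a point $y$ of one of the intervals $G_i$ of \S\ref{s:long}. If $y\notin J_D$, then $y$ is at distance $\lesssim\delta_k$ from an endpoint of $J_D$. If $y\in J_D$, then $y$ lies in a child $P$. Either $P$ is short, or $y$ is not strictly between the endpoints of $J_P$. In both cases, $y$ is at distance $\lesssim\delta_k$ from an endpoint of $J_P$, using Lemma \ref{l:geometry}(1) in the second. The claim now follows from (P3), because endpoints of $\delta_k$-runs are also endpoints of $\delta_{k+1}$-runs.

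Only levels with $\delta_k\lesssim r$ occur among the $e_i$. Hence the endpoints given by the claim lie in a set of diameter $\lesssim r$, and so, by \eqref{e:mono}, in an interval $F$ with $\diam F\lesssim r$. Let $g_1,g_2,\dots$ be the lengths of the gaps of $F$. Each endpoint serves $\lesssim1$ edges of level $k$, so the number of edges $e_i$ of level $k$ is $\lesssim1+\#\{j:g_j>\delta_{k+1}\}$. Summing geometric series and applying Lemma \ref{l:gaps} and \eqref{e:trees}, we find that
\[ \sum_i|e_i|^s\lesssim r^s+\sum_j\ \sum_{k:\,\delta_{k+1}<g_j}\delta_k^s\lesssim r^s+\sum_jg_j^s\lesssim r^s+T_s(F)\lesssim r^s.\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{t:snow}}
We use the von Koch arc generated by two similarities of ratio $2^{-1/s}$; see \cite[\S4.4]{Assouad}. It joins the ends of a unit segment and has a parameterization on $[0,1]$ that satisfies \eqref{e:biholder}. It lies in the isosceles triangle over the segment with base angles $\theta$, where $\cos\theta=2^{1/s-1}$. Since $s<2$, we have $\theta<\pi/4$. When $s=1$, the arc is the segment itself.

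Replace each edge $e$ of $\G$ by a similar copy of this arc, traversed in time $|e|^s$. This defines a map $f:\R\to\R^2$. Let $f(t)$ and $f(t')$ lie over the edges $e$ and $e'$, where $|e|\geq|e'|$. We show that
\begin{equation}\label{e:goal}
|f(t)-f(t')|^s\simeq|t-t'|.
\end{equation}

\emph{Case 1: $\dist(e,e')\leq5|e|$.} By (E), there are $\lesssim1$ edges from $e$ to $e'$. They have comparable lengths and turn at most once, by a right angle. If $e=e'$, then \eqref{e:goal} is a property of the von Koch arc. If $e$ and $e'$ share a vertex $v$, then their triangles are separated at $v$ by an angle of at least $\pi/2-2\theta>0$. Thus,
\[ |f(t)-f(t')|\simeq|f(t)-v|+|v-f(t')|, \]
and \eqref{e:goal} follows from the case $e=e'$. Otherwise, the two triangles are at distance $\simeq|e|$, and $|t-t'|\simeq|e|^s$.

\emph{Case 2: $r=\dist(e,e')>5|e|$.} Then $|f(t)-f(t')|\simeq r$. Let $e_0,\dots,e_l$ be the edges from $e$ to $e'$, so that $l\geq2$. Adjacent edges have comparable lengths, so $|t-t'|\simeq\sum_i|e_i|^s$. Lemma \ref{l:mass} gives \eqref{e:goal}.

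The curve $f(\R)$ contains the ports of all pieces, so it passes within distance $\zeta$ of every point of $E$.

Finally, let $E$ be an arbitrary swap-free set with $s$-balanced trees. Apply the construction to finite sets $E_j$ that increase to a dense subset of $E$, with $\zeta=1/j$. Translate the parameters so that $f_j(0)$ converges to a point of $E_1$. The maps $f_j$ satisfy \eqref{e:biholder} with a common constant. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a map $f$ that satisfies \eqref{e:biholder}. The lower bound in \eqref{e:biholder} keeps the time at which $f_j$ passes near a given point bounded. Hence the closed set $f(\R)$ contains every $E_j$, and therefore $E$. \qed

\part{Applications and Further Results}

In \S\ref{s:line}, we prove Theorem \ref{t:metric} and Corollary \ref{c:algorithm}, using only \S\S\ref{s:prelim} and \ref{s:sort} for the constructions. In \S\ref{s:chord}, we return to beta numbers and prove Corollary \ref{c:chord}. The examples in \S\ref{s:examples} show how the hypotheses are checked and that they are independent.

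\section{Embeddings into the line}\label{s:line}

\subsection{Proof of Theorem \ref{t:metric}}
(1) The inverse of a quasisymmetric embedding into $\R$ is quasisymmetric. It follows that $X$ is doubling and that the order induced by the embedding is monotone; see \cite[\S2]{TV}. Hence $X$ is swap-free.

Conversely, let $X$ be doubling with a $C$-monotone order, and let $F\subset X$ be finite. For each gap of $F$, attach a segment of the same length between its two points. Define the distance between points $w,w'$ on different segments to be the minimum of $|w-u|+d(u,u')+|u'-w'|$, over the endpoints $u$ and $u'$ of the respective segments. This gives a metric arc $\widehat F$ that contains $F$ isometrically. If $u,u'$ attain the minimum, then the subarc between them has diameter at most $2C\,d(u,u')$. Therefore, the subarc between $w$ and $w'$ has diameter at most $2C\,d(w,w')$.

Next, we check that $\widehat F$ is doubling. Let $B$ be a ball of radius $r$. Segments of length at most $r/10$ lie within $r/10$ of $F$, so the doubling property of $X$ controls them. Of the longer segments that meet $B$, all but one have an endpoint in $B$. If we take every second such segment, then these endpoints are $r/(10C)$-separated by \eqref{e:mono}. Thus, boundedly many longer segments meet $B$, and $\widehat F$ is doubling with a constant independent of $F$.

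A theorem of Tukia and V\"ais\"al\"a \cite[Theorem 4.9]{TV} states that a doubling metric arc of bounded turning is quasisymmetrically equivalent to an interval, with distortion function depending only on the two constants. We obtain embeddings $g_F:F\to\R$ with a common function $\omega$. Fix distinct $a,b\in X$, consider only sets $F$ that contain them, and normalize so that $g_F(a)=0$ and $g_F(b)=1$. For each $x$, the values $g_F(x)$ are bounded. By Tychonoff's theorem, a subnet converges pointwise as $F$ increases. The limit is nonconstant and satisfies the quasisymmetry inequality, so it is injective.

(2) Necessity was shown at the beginning of \S\ref{s:holder}. Conversely, let $X$ have a $C$-monotone order and satisfy \eqref{e:trees}. For finite $F\subset X$ and $x\in F$, let $g_F(x)$ be the sum of the $s$-th powers of the lengths of the gaps of $F$ before $x$. For $x<z$ in $F$, apply Lemma \ref{l:gaps} to $F\cap[x,z]$. With \eqref{e:trees} and \eqref{e:mono}, it gives
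\begin{equation}\label{e:embedding}
M^{-1}d(x,z)^s\leq g_F(z)-g_F(x)\leq MC^{2s}d(x,z)^s.
\end{equation}
Subtract constants so that the maps vanish at a fixed point, and pass to a pointwise limit as before.

(3) Put $T=\sup_FT_s(F)$. If $X$ is the image of a subset of $[0,1]$ under a $(1/s)$-H\"older map with constant $H$, then listing $F$ in the order of chosen preimages shows that $T\leq H^s$. Conversely, fix a $C$-monotone order and use the classical variation function
\[ g(x)=\sup\Big\{\sum_{i=1}^md(x_{i-1},x_i)^s:\ m\geq0,\ x_0<\dots<x_m=x\Big\}. \]
By Lemma \ref{l:gaps}, $0\leq g\leq C^sT$. Also, $g(z)\geq g(x)+d(x,z)^s$ for $x<z$. After rescaling its domain, $g^{-1}$ is an injective $(1/s)$-H\"older map from a subset of $[0,1]$ onto $X$, with constant at most $CT^{1/s}$. \qed

\subsection{Proof of Corollary \ref{c:algorithm}}
Suppose that $d(x,y)\leq|g(x)-g(y)|\leq c\,d(x,y)$ for some $g:X\to\R$. Then $X$ has a $c$-monotone order, so it is $(1/c)$-swap-free. Also, $\diam F\leq T_1(F)\leq c\diam F$ for all $F\subset X$.

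If $X$ has $n$ points, then the graph of $\e$-moves has fewer than $n^2$ vertices and changes at no more than $n^3$ values of $\e$. Find the largest $\e\leq1$ for which there is no swap; it is at least $1/c$. The proof of Theorem \ref{t:order} then gives, in polynomial time, a $C$-monotone order with $C\leq4c^3$. Place the points on the line in this order, preserving the length of each gap. No distance decreases. By the upper bound in \eqref{e:embedding}, no distance increases by a factor of more than $cC^2\leq16c^7$. \qed

\section{Subsets of chord-arc curves}\label{s:chord}

\begin{proof}[Proof of Corollary \ref{c:chord}]
Here implicit constants may depend on $N$ and on the constants in the hypotheses. Suppose that $E$ lies on a chord-arc curve. The order along the curve is monotone, so $E$ is swap-free. The part of the curve in $B(x,3r)$ lies in a subarc of length $\lesssim r$. Applying the Analyst's Traveling Salesman Theorem to this subarc gives \eqref{e:carleson}.

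Conversely, assume \eqref{e:carleson}, and let $F\subset E$ be finite with diameter $r>0$. The cubes $Q$ with $\diam Q\leq r$ and $3Q\cap F\neq\emptyset$ lie in a ball of radius $\lesssim r$, and $\beta_F\leq\beta_E$. At each larger scale, there are $\lesssim1$ cubes with $3Q\cap F\neq\emptyset$, and they satisfy $\beta_F(3Q)\leq r/\diam Q$. Hence
\[ \sum_{Q\in\Delta(\R^N)}\beta_F(3Q)^2\diam Q\lesssim r. \]
Thus, $F$ lies on a curve of length $\lesssim r$, and $r\leq T_1(F)\lesssim r$. That is, $E$ has $1$-balanced trees.

Suppose that $E$ is also swap-free. If $N=2$, apply Theorem \ref{t:snow}. If $N\geq3$, then Theorem \ref{t:metric}(2) shows that $E$ is a bi-Lipschitz image of a subset of $\R$. By a theorem of David and Semmes \cite[Proposition 17.1]{DS}, every bi-Lipschitz map from a subset of $\R$ into $\R^N$, $N\geq3$, extends to a bi-Lipschitz map on $\R$, with constant depending only on the original constant and $N$.
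\end{proof}

\section{Examples}\label{s:examples}

\begin{ex}[a line and a point]\label{ex:line}
Let $E=(\R\times\{0\})\cup\{p\}$, where $p=(0,1)$. Then $T_1(F)\leq2\diam F$ for all finite $F\subset E$, so $E$ has $1$-balanced trees. However, $E$ has an $\e$-swap for every $\e$. Take $R>1/\e$, and put $a=(-R,0)$, $b=(R,0)$, and $o=(0,0)$. Each arrow in
\[ (a,p)\longrightarrow(b,p)\longrightarrow(b,o)\longrightarrow(b,a)\longrightarrow(o,a)\longrightarrow(p,a) \]
is either a sequence of small steps along the line, or a single step of length $1$ taken while the other salesman is at distance at least $R$.
\end{ex}

\begin{ex}[the tree bounds]
A line is swap-free and satisfies the upper bound in \eqref{e:trees} for every $s\geq1$. It fails the lower bound for every $s>1$, as equally spaced points show. An $s$-snowflake with $s>1$ is swap-free and satisfies the lower bound with exponent $1$, but it fails the upper bound with exponent $1$. Together with Example \ref{ex:line}, this shows that none of the three hypotheses in Theorem \ref{t:snow} can be dropped.
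\end{ex}

\begin{ex}[uniformly disconnected sets]
Suppose that every finite chain in $E\subset\R^2$ from $x$ to $z$ has a step of length at least $c|x-z|$, for a fixed $c>0$. The infimum of the longest step over all such chains is an ultrametric comparable to the Euclidean distance. A finite ultrametric space has a $1$-monotone order, namely any order in which all balls are intervals. Hence $E$ is swap-free, and Theorem \ref{t:qc} recovers MacManus' result that $E$ lies on a quasicircle.

We also have $T_s(F)\geq(c\diam F)^s$. If $s$ exceeds the Assouad dimension of $E$, take nested maximal $2^{-k}\diam F$-separated subsets of $F$, and join each new point to a nearest point of the previous subset. The resulting geometric series gives the upper bound in \eqref{e:trees}. Thus, $E$ lies on a planar $s$-snowflake for every $s\in[1,2)$ greater than its Assouad dimension.
\end{ex}

\end{document}
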